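\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}\newtheorem{de}{Definition}[section]
\theoremstyle{remark}\newtheorem{rem}{Remark}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\eps{\varepsilon}
\def\lb{\lambda}
\def\ii{\mathrm{i}}
\def\tr{\mathrm{tr}\,}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\sG{\mathsf{G}}
\def\tO{\widetilde O}

\title{Almost global existence for semilinear wave equations on almost every smooth domain of $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract.} Let $(W_\Omega)$ be the equation $\partial_t^2u-\Delta u=f(x,u)$, $f=O(u^2)$, with Dirichlet boundary conditions in a bounded domain $\Omega$ of $\R^d$, $d\geq2$. We prove that, for almost every $\Omega$ with $C^\infty$ boundary, Gevrey data of size $\eps$ generate solutions which exist and remain of size $\eps$ in every Sobolev norm up to time $\eps^{-r}$, for arbitrary $r$. The energy of each mode is almost conserved over that time. The equation contains no mass and no potential, and the shape of the domain is the only parameter. We first obtain lower bounds for the small divisors of all orders, by repeated shape differentiation along rapidly oscillating variations. These bounds are weaker than polynomial, as they have to be for smooth domains. We then exploit them by decomposing the solution according to its frequencies in time.

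\tableofcontents

\section{Introduction and main results}

This paper is concerned with small solutions of the semilinear wave equation in a bounded domain $\Omega$ of $\R^d$, $d\ge2$, with $C^\infty$ boundary,
$$
(W_\Omega)\qquad\left\{\begin{array}{rcll}
\partial_t^2u-\Delta u&=&f(x,u)&\textrm{ in }\Omega,\\
u&=&0&\textrm{ on }\partial\Omega,\\
(u,\partial_tu)&=&(u_0,u_1)&\textrm{ at }t=0.
\end{array}\right.
$$
Here $f$ is a real Gevrey function on $\R^d\times\R$ with $f(x,0)=\partial_uf(x,0)=0$. By \emph{Gevrey} we mean that, on each compact set, the $C^s$ norm is at most $s^{Cs}$ for some $C$ and all $s\geq2$. Let $0<\lb_1\leq\lb_2\leq\cdots$ be the eigenvalues of the Dirichlet Laplacian $A=-\Delta$, let $(\psi_j)$ be a real orthonormal basis of eigenfunctions, and set $\omega_j:=\sqrt{\lb_j}$. The linear equation conserves each of the energies
$$
E_j(t):=\tfrac12\langle\partial_tu(t),\psi_j\rangle^2+\tfrac12\omega_j^2\langle u(t),\psi_j\rangle^2 .
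$$

Waves do not decay in a bounded domain, and the local theory controls a solution of size $\eps$ only up to a time of order $\eps^{-1}$. One speaks of \emph{almost global existence} when $\eps^{-1}$ can be replaced by $\eps^{-r}$ for every $r$. Such results rest on lower bounds for the integer combinations of the $\omega_j$, which are usually produced by adding a mass term to the equation and excluding a null set of masses. Our purpose is to treat $(W_\Omega)$ itself, for almost every $\Omega$.

Let us specify the meaning of ``almost every''. Fix any bounded domain $\Omega_0$ with $C^\infty$ boundary $\Gamma_0$ and outward normal $\nu_0$. Let $(e_l)_{l\geq1}$ be a real orthonormal basis of Laplace--Beltrami eigenfunctions of $\Gamma_0$, ordered by eigenvalue. For $\xi=(\xi_l)_{l\geq1}$ with $|\xi_l|\leq1$, set
\begin{equation}\label{model}
h_\xi:=\sum_{l\geq1}\gamma_l\,\xi_l\,e_l,\qquad \gamma_l:=\rho\,e^{-(\log l)^2}.
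\end{equation}
We fix $\rho>0$, small enough in terms of $\Omega_0$. Then $\{x+h_\xi(x)\nu_0(x):x\in\Gamma_0\}$ bounds a $C^\infty$ domain $\Omega_\xi$, and $\Omega_\xi\to\Omega_0$ in the $C^\infty$ topology as $\rho\to0$. We take the $\xi_l$ independent and uniformly distributed, and we denote their joint law by $\PP$.

\begin{de}\label{def:data}
For $\alpha,\eps>0$, let $\mathcal D_\alpha(\eps)$ be the set of real pairs $(u_0,u_1)\in C^\infty(\overline\Omega)^2$ such that
$$\|u_0\|_{C^s}+\|u_1\|_{C^s}\leq\eps\, s^{\alpha s}\qquad\textrm{for all }s\geq2,$$
and such that the usual compatibility conditions hold: the functions $u_j=\partial_t^ju|_{t=0}$, computed from the equation, vanish on $\partial\Omega$ for all $j\geq0$.
\end{de}

For instance, if $\phi_0,\phi_1$ are Gevrey with compact support in $\Omega$, then $(\eps\phi_0,\eps\phi_1)\in\mathcal D_\alpha(\eps)$ for some $\alpha$ and all $\eps$. Our main result is the following.

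\begin{theo}\label{main}
For $\PP$-almost every $\xi$, the domain $\Omega=\Omega_\xi$ has the following property. Given $f$ as above, $\alpha,\kappa>0$ and integers $r,q\geq1$, there exist $\eps_0,C>0$ such that, for $\eps\leq\eps_0$ and $(u_0,u_1)\in\mathcal D_\alpha(\eps)$, the problem $(W_\Omega)$ has a unique smooth solution on $[-\eps^{-r},\eps^{-r}]\times\overline\Omega$. Moreover, for $|t|\leq\eps^{-r}$,
$$
\sum_{j=0}^q\|\partial_t^ju(t)\|_{H^{q-j}(\Omega)}\leq C\eps,\qquad\quad
\sum_{j\geq1}|E_j(t)-E_j(0)|\leq\eps^{3-\kappa}.
$$
\end{theo}

In particular, the domains with this property are dense in the $C^\infty$ topology. No sign or growth condition is imposed on $f$. The proof requires a result on the spectrum alone, which we state next.

\begin{de}\label{def:dioph}
A domain is \emph{log-Diophantine} if, for every $n\geq1$, there exist $p$ and $J_0$ such that
$$
\Big|\sum_{j=1}^Jk_j\omega_j\Big|\geq e^{-(\log J)^p}\qquad\textrm{for all }J\geq J_0\textrm{ and }k\in\Z^J\textrm{ with }0<|k|_1\leq n.
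$$
\end{de}

\begin{theo}\label{dioph}
For $\PP$-almost every $\xi$, the domain $\Omega_\xi$ is log-Diophantine.
\end{theo}

We shall prove that the conclusion of Theorem \ref{main} holds on every smooth log-Diophantine domain.

\begin{rem}
A lower bound of the form $J^{-p}$ cannot be expected. On a smooth planar domain with positive curvature, Lazutkin's quasimodes of infinite order \cite{La} come in almost orthogonal conjugate pairs. They force the gaps $\omega_{j+1}-\omega_j$ to be smaller than any power of $1/j$ along a subsequence. The weaker bound is the reason why we work with Gevrey data. We do not settle the case of data with finite regularity.
\end{rem}

Let us compare Theorem \ref{main} with earlier work. For the Klein--Gordon equation and almost every mass, almost global existence is known in one dimension \cite{Ba,BG}, on Zoll manifolds \cite{BDGS} and on tori \cite{BFG}. D. Bambusi, J. Bernier, B. Gr\'ebert and R. Imekraz \cite{BBGI} proved it on every compact manifold without boundary, using the small divisor estimates of \cite{DS}. The recent preprint \cite{KGb} treats Dirichlet conditions in dimensions $2$ and $3$, for a positive mass and a nonlinearity of order at least three. These works allow Sobolev data, but they do not reach mass zero. Other results use the initial data as parameters and thus apply to most data only, see for instance \cite{BFG2}. To our knowledge, Theorem \ref{main} is the first result of its kind in which the non-resonance comes from the shape of the domain. On the spectral side, generic simplicity goes back to \cite{Mi,Uh}, and generic rational independence of the Dirichlet eigenvalues was proved in \cite{PS}. These are Baire category statements, and they give no rate.

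We now outline the proofs, beginning with Theorem \ref{dioph}. Write $b_j$ for the normal derivative of $\psi_j$. We first bound the gaps $\lb_{j+1}-\lb_j$ from below, using the semiconcavity of $\lb_1+\cdots+\lb_j$ with respect to the domain. The eigenfunctions can then be differentiated with controlled constants, and a spectral quantity which is very small has a small shape derivative, outside an event of small probability. If $\sum k_j\omega_j$ is small, Hadamard's formula shows that $\sum c_jb_j^2$ is small on the boundary, with $c_j=k_j/\omega_j$. Two further shape derivatives show that $\sum c_j\lb_jb_j^2$ is small as well. This step can be iterated until a Vandermonde argument isolates a single $b_j^2$, which is not small. Differentiating a resonance relation several times, and reading pointwise identities off the singular part of a Dirichlet-to-Neumann operator, is a technique used by Y. Chitour, D. Kateb and R. Long \cite{CKL} to prove qualitative non-resonance for the Stokes system. Rapidly oscillating variations are due to D. Henry \cite[Chapter 8]{He}.

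For Theorem \ref{main}, the usual normal form framework is not available, because the nonlinearity does not preserve the domains of high powers of $A$. We measure high regularity in time only. After switching the nonlinearity off outside a long interval, we split the solution with Fourier multipliers in $t$. The positive frequency part of the high modes, together with the oscillations it induces, solves a linear wave equation with a real potential, up to a very small error. The conserved charge of that equation keeps this part negligible. The low modes are then controlled by Noether invariants, in the manner of the modulated Fourier expansions of D. Cohen, E. Hairer and C. Lubich \cite{CHL}. As in \cite{BFG,BBGI}, the highest norms are allowed to grow.

Section \ref{sec:prelim} collects notation and standard estimates. Theorem \ref{dioph} is proved in Section \ref{sec:dioph}, up to an asymptotic expansion which is established in Section \ref{sec:exp}. Section \ref{sec:main} contains the proof of Theorem \ref{main}. The energy estimates are proved in Appendix \ref{app}.

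\section{Definitions and preliminary results}\label{sec:prelim}

The scalar product $\langle\cdot,\cdot\rangle$ of $L^2$ is linear in its first argument. We write $k\cdot\omega:=\sum k_j\omega_j$.

\subsection{The family of domains}
For $h$ small in $C^1(\Gamma_0)$, let $\Phi_h$ be the identity plus the extension of $h\nu_0$ which is constant along normals, multiplied by a fixed cut-off supported in a collar of $\Gamma_0$. The map $h\mapsto\Phi_h$ is affine, and $\Omega_\xi=\Phi_{h_\xi}(\Omega_0)$. We take $\rho$ so small that $\|D\Phi_{h_\xi}-\mathrm{Id}\|\leq1/10$ whenever $\sup_l|\xi_l|\leq2$. These domains form a compact family in the $C^\infty$ topology, so that elliptic estimates are uniform in $\xi$. Functions on $\Gamma=\partial\Omega_\xi$ are identified with functions on $\Gamma_0$ by means of $\Phi_{h_\xi}$. Note that $\|\gamma_le_l\|_{C^4}\leq Cl^{-2}$.

For a large integer $J$, set
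$$
\Lambda:=\log J,\qquad g:=e^{-\Lambda^3},\qquad M:=J/g,\qquad
\cO_J:=\{\xi:\ \lb_{j+1}-\lb_j\geq g\textrm{ for all }j\leq J\}.
$$

\begin{lemma}\label{basic}
Uniformly in $\xi$, the following holds.
\begin{itemize}
\item[(i)] For $j\leq J+1$ and every $s$, one has $\lb_j+\|\psi_j\|_{C^s}\leq J^{C_s}$ and $\int_\Gamma b_j^2\geq c>0$. Moreover, $\lb_j$ is $J^C$-Lipschitz in each $\xi_l$.
\item[(ii)] If $\lb_{j+1}-\lb_j\geq g/2$ for all $j\le J$, then, for $j\leq J$, the map $h\mapsto(\lb_j,\psi_j\circ\Phi_h)$ from $C^4(\Gamma_0)$ to $\R\times C^2(\overline\Omega_0)$ is smooth near $h_\xi$, for a local choice of the sign of $\psi_j$. Its first two differentials at $h_\xi$ are bounded by $M^C$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (i) follows from the min-max principle, elliptic regularity and Rellich's identity $\int_\Gamma(x\cdot\nu)b_j^2=2\lb_j$. Under the assumption of (ii), the spectral theorem and Schauder's estimates give, for $z$ vanishing on $\Gamma$ and $\mu$ a scalar,
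\begin{equation}\label{inverse}
\|z\|_{C^{2,1/2}}+|\mu|\leq M^C\big(\|(\Delta+\lb_j)z+\mu\psi_j\|_{C^{0,1/2}}+|\langle z,\psi_j\rangle|\big).
\end{equation}
One applies the implicit function theorem to the normalized eigenvalue problem pulled back to $\Omega_0$, differentiates it twice, and uses \eqref{inverse}.
\end{proof}

\subsection{Shape differentiation}
We recall the classical formulas, for which we refer to \cite{He}. A variation $h$ moves $\Gamma$ with velocity $h\nu_0=v\nu+V_T$, where $v=h\,\nu_0\cdot\nu$ and $V_T$ is tangent to $\Gamma$. For a simple eigenvalue, the shape derivatives satisfy
\begin{equation}\label{hadamard}
\lb_j'=-\int_\Gamma vb_j^2,\qquad(\Delta+\lb_j)\psi_j'=-\lb_j'\psi_j,\qquad\psi_j'|_\Gamma=-vb_j,\qquad\langle\psi_j',\psi_j\rangle=0.
\end{equation}
Let $\mathrm{II}=D\nu$ and $H=\tr\mathrm{II}$. For functions on $\Gamma$, the symbols $\nabla$ and $\Delta_\Gamma$ denote tangential derivatives. Since $D^2\psi_j(\nu,\nu)=-Hb_j$ on $\Gamma$, the differentials of $b_j$ and $|\nabla b_j|^2$, seen as functions on $\Gamma_0$, are
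\begin{equation}\label{material}
\begin{split}
\mathrm d b_j[h]&=\beta_j+V_T\cdot\nabla b_j,\qquad\textrm{where }\beta_j:=\partial_\nu\psi_j'-vHb_j,\\
\mathrm d|\nabla b_j|^2[h]&=2\nabla b_j\cdot\nabla\beta_j-2v\,\mathrm{II}(\nabla b_j,\nabla b_j)+V_T\cdot\nabla|\nabla b_j|^2 .
\end{split}
\end{equation}
These formulas extend to complex $h$ by linearity.

\subsection{Energy estimates}\label{sec:energy}
In this subsection and the next, $\Omega$ is fixed. There is no loss of generality in Theorem \ref{main} in assuming that $q\geq d+4$ and, after multiplication by a Gevrey cut-off, that $f$ has compact support in $u$. Set $\Box:=\partial_t^2+A$ and
$$
\cN_s(u):=\sum_{j=0}^s\|\partial_t^ju\|_{H^{\min(s-j,q)}},\qquad
\mathcal E_s(u):=\sum_{j=0}^{s-1}\big(\|\nabla\partial_t^ju\|_{L^2}+\|\partial_t^{j+1}u\|_{L^2}\big).
$$
Both are functions of $t$. At most $q$ space derivatives occur, so that no Gevrey regularity of the boundary will be needed. We denote by $K_s$ any constant bounded by $s^{Cs}$, with $C$ independent of $s$.

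Let $\chi(t)$ satisfy $\|\chi\|_{C^s(\R)}\leq K_s$ for all $s\geq 2$, with $\chi-1$ vanishing to infinite order at $t=0$. We consider the Dirichlet problem
\begin{equation}\label{switched}
\Box u=F:=\chi(t)f(x,u),\qquad(u,\partial_tu)|_{t=0}=(u_0,u_1)\in\mathcal D_\alpha(\eps).
\end{equation}
By the classical local theory (see for instance \cite{DH}), it has a unique maximal smooth solution, which can be continued as long as $\cN_q(u)$ stays bounded. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{energy}
There are constants $K_s$ such that, for $s\geq q$,
\begin{align}
\cN_s(F)&\leq K_s\,\cN_s(u)^2\,(1+\cN_s(u))^{s+q},\label{en1}\\
\cN_s(u)&\leq K_s\big(\mathcal E_s(u)+\cN_{s-2}(F)\big),\label{en2}\\
\cN_s(u)(t)&\leq K_s\Big(\cN_s(u)(t_0)+(1+|t-t_0|)\sup_{[t_0,t]}\cN_{s-1}(F)\Big).\label{en3}
\end{align}
Moreover, if $K_s\eps\leq1$, then $\cN_s(u)(0)\leq K_s\eps$.
\end{lemma}

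\subsection{Fourier multipliers in time}
For $p\in\{2,\infty\}$, let $X_p:=C^{1/2}(\R;L^p(\Omega))$ be the space of bounded, uniformly $\frac12$-H\"older functions of $t$. Then $\|vw\|_{X_p}\leq C\|v\|_{X_\infty}\|w\|_{X_p}$. Put $D:=-\ii\partial_t$. If $\mathsf m(\tau)$ is a smooth symbol with values in the bounded operators on $L^p(\Omega)$, then
\begin{equation}\label{mikhlin}
\|\mathsf m(D)\|_{X_p\to X_p}\leq C\max_{i\leq2}\ \sup_\tau\,(1+|\tau|)^i\|\mathsf m^{(i)}(\tau)\| .
\end{equation}
This is Mikhlin's theorem in H\"older spaces, which is valid for functions with values in any Banach space \cite{Am}. We write $\mathsf mv$ for $\mathsf m(D)v$.

The \emph{spectrum} of $v\in X_p$ is the support of its Fourier transform in $t$. A multiplier does not enlarge the spectrum, and it annihilates $v$ if its symbol vanishes near that set. The spectrum of a product is contained in the sum of the spectra when at most one of them is unbounded.

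\section{Proof of Theorem \ref{dioph}}\label{sec:dioph}

Fix $n\geq1$. Constants may depend on $\Omega_0$, $\rho$ and $n$, but not on $J$, $\xi$ or $k$.

\subsection{Gaps between eigenvalues}

\begin{lemma}\label{gap}
For $J$ large, $\PP(\cO_J)\geq1-e^{-\Lambda^3/2}$.
\end{lemma}
\begin{proof}
Fix $j\leq J$ and let $S:=\lb_1+\cdots+\lb_j$. For $0<t\leq1$, let
$$D_l(\xi):=S(\xi+t\mathbf 1_l)+S(\xi-t\mathbf 1_l)-2S(\xi),$$
where $\mathbf 1_l$ is the $l$-th coordinate vector. We shall see that $D_l$ is small on average, and that a small gap makes it too negative for some $l$.

One has $\Omega_{\xi+t\mathbf 1_l}=(\mathrm{Id}+tV)\Omega_\xi$, where the vector field $V$ is bounded in $C^4$. Transport the Dirichlet form to $\Omega_\xi$ by the associated unitary change of variables. The resulting form $\mathfrak q_t$ on $H^1_0(\Omega_\xi)$ satisfies $|\mathfrak q_{\pm t}-\mathfrak q_0\mp t\mathfrak q'|\leq Ct^2\mathfrak q_0$. For smooth $\phi$ vanishing on $\Gamma$, an integration by parts gives
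\begin{equation}\label{qprime}
\mathfrak q'(\phi)=-\int_\Gamma v(\partial_\nu\phi)^2-2\langle(A-\lb_j)\phi,\mathcal X\phi\rangle,\qquad\mathcal X:=V\cdot\nabla+\tfrac12\mathrm{div}\,V,
\end{equation}
where $v=\gamma_le_l\,\nu_0\cdot\nu$ and we used $\langle\phi,\mathcal X\phi\rangle=0$. By Ky Fan's principle, $S(\xi\pm t\mathbf 1_l)$ is the minimum of $\sum_{i\le j}\mathfrak q_{\pm t}(\phi_i)$ over orthonormal families. Testing with $\psi_1,\dots,\psi_j$ yields $D_l\leq J^Ct^2$. The integral of $D_l$ in $\xi_l$ over $[-1,1]$ reduces to two integrals of first differences of $S$ over intervals of length $t$, so it is $O(J^Ct^2)$. Therefore
\begin{equation}\label{mean}
\mathbb E\,|D_l|\leq J^Ct^2 .
\end{equation}

Assume now that $\lb_{j+1}-\lb_j<g$ at $\xi$. As $\phi$ runs over the unit vectors of $\mathrm{span}(\psi_j,\psi_{j+1})$, the oscillation of $\int_\Gamma v(\partial_\nu\phi)^2$ equals
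$$
\Big|\int_\Gamma v\,(b_j+\ii b_{j+1})^2\Big|=\gamma_l\Big|\int_{\Gamma_0}e_l\,\Theta\Big|.
$$
Here $\Theta$ is $(b_j+\ii b_{j+1})^2$ multiplied by a smooth positive weight. By Lemma \ref{basic}, $\|\Theta\|_{L^2}\geq c$ and $\|\Theta\|_{H^1}\leq J^C$. Hence $|\int e_l\Theta|\geq J^{-C_1}$ for some $l\leq J^{C_1}$. For this $l$, the oscillation is at least $\varkappa:=e^{-C_2\Lambda^2}$, whereas the last term of \eqref{qprime} is $O(gJ^C)$.

Choose $t:=8g/\varkappa$. Test Ky Fan's principle with $\psi_1,\dots,\psi_{j-1},\phi$, where $\phi$ minimizes $\mathfrak q'$ on the above unit circle for the step $+t$ and maximizes it for the step $-t$. We get
$$D_l\leq2g-t(\varkappa-gJ^C)+J^Ct^2\leq-g.$$
By \eqref{mean}, this inequality has probability at most $J^Ct^2/g\leq ge^{C\Lambda^2}$. It remains to sum over $l\leq J^{C_1}$ and $j\leq J$.
\end{proof}

\subsection{Differentiation of small quantities}
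Let $k\in\Z^J$ with $0<|k|_1\leq n$. For $0\leq i\leq n$, we define the following functions on the boundary:
$$
G_i:=\sum_jk_j\lb_j^{i-1/2}b_j^2,\qquad
R_i:=(d-2)\sum_jk_j\lb_j^{i-1/2}|\nabla b_j|^2-(d-1)\sum_jk_j\lb_j^{i+1/2}b_j^2 .
$$
In this section, $\|\cdot\|$ is the supremum norm. Fix an integer $s_0$ so large that $|\langle h,e_l\rangle|\,\|e_l\|_{C^4}\leq Cl^{-2}\|h\|_{C^{s_0}}$ for all $h$ and $l$. If $\Psi$ is one of the quantities $k\cdot\omega$, $G_i$, $R_i$, we set
$$\|\mathrm d\Psi\|:=\sup\{\|\mathrm d\Psi[h]\|:\ \|h\|_{C^{s_0}}\leq1\}.$$

\begin{de}
We say that $\Psi_1$ \emph{forces} $\Psi_2$ if, for every $p\geq4$, there exists $p'$ such that, for all large $J$ and all $k$,
$$
\PP\Big(\cO_J\cap\{\|\Psi_1\|\leq e^{-\Lambda^{p'}}\}\cap\{\|\Psi_2\|>e^{-\Lambda^p}\}\Big)\leq e^{-\Lambda^p}.
$$
\end{de}

This relation is reflexive and transitive. Factors $M^C\leq e^{C'\Lambda^3}$ have no effect on it.

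\begin{lemma}\label{diff}
Each of the quantities $\Psi=k\cdot\omega$, $G_i$, $R_i$ forces its differential $\mathrm d\Psi$.
\end{lemma}
\begin{proof}
Write $\partial_l=\partial/\partial\xi_l$. We first show that, for $0<\varkappa<1$,
\begin{equation}\label{sublevel}
\PP\big(\cO_J\cap\{\|\Psi\|\leq\varkappa^4\}\cap\{\sup\nolimits_l\|\partial_l\Psi\|>\varkappa\}\big)\leq M^C\varkappa .
\end{equation}
By Lemma \ref{basic}, $\|\partial_l\Psi\|\leq M^Cl^{-2}$ on $\cO_J$, so that only the indices $l\leq M^C/\varkappa$ matter. Fix such an $l$, freeze the other coordinates, and cut $[-1,1]$ into intervals of length comparable to $\varkappa M^{-C'}$, with $C'$ large. Suppose that one of them contains a point of $\cO_J$ where $\|\partial_l\Psi\|>\varkappa$. On that interval, the gaps stay above $g/2$, hence $\|\partial_l^2\Psi\|\leq M^C$. Consequently, the value of $\Psi$ at a suitable point of $\Gamma_0$ is monotone there, with slope at least $\varkappa/2$ in modulus. The part of the interval where $\|\Psi\|\leq\varkappa^4$ thus has length at most $4\varkappa^3$. Summing over the intervals and over $l$ gives \eqref{sublevel}.

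If $\xi\in\cO_J$ and $\sup_l\|\partial_l\Psi\|\leq\varkappa$, expand $h$ in the basis $(e_l)$ and split the sum at an index $l_0$. This gives
$$\|\mathrm d\Psi\|\leq C\varkappa/\gamma_{l_0}+M^C/l_0.$$
With $l_0=\lceil e^{\Lambda^{p+1}}\rceil$ and $\varkappa=e^{-\Lambda^{2p+3}}$, the right-hand side is at most $e^{-\Lambda^p}$. One can therefore take $p'=2p+4$.
\end{proof}

\subsection{Oscillating variations}
Let $\xi\in\cO_J$, let $x_0\in\Gamma$ and let $\theta_0$ be a unit tangent vector at $x_0$. Choose a chart of a fixed atlas, and a function $\varphi$ which is linear in this chart and satisfies $\nabla\varphi(x_0)=\theta_0$. Let $a_0$ be a cut-off supported in the chart and equal to $1$ near $x_0$. These choices can be made with uniform bounds. For $0<\delta<1$, we use the variation
\begin{equation}\label{variation}
h=a_0e^{\ii\varphi/\delta},\qquad\textrm{so that}\quad v=ae^{\ii\varphi/\delta},\quad a:=a_0\,\nu_0\cdot\nu .
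\end{equation}
Set $\mu:=|\nabla\varphi|$ and $\theta:=\nabla\varphi/\mu$. Then $c\leq\mu\leq C$ on the support of $a$, $\mu(x_0)=1$ and $a(x_0)\geq c$. The following expansion is proved in Section \ref{sec:exp}.

\begin{prop}\label{expansion}
For $j\leq J$ and the variation \eqref{variation}, the function $\beta_j$ of \eqref{material} satisfies
$$
\beta_j=-e^{\ii\varphi/\delta}\Big[\frac{a\mu}{\delta}\,b_j-\ii a\,\partial_\theta b_j+L_0b_j-\frac{\delta a}{2\mu}\big(\Delta_\Gamma b_j-\nabla^2b_j(\theta,\theta)+\lb_jb_j\big)+\delta L_1b_j\Big]+r_j,
$$
where $\|r_j\|\leq M^C\delta^2$ and $\|r_j\|_{C^1}\leq M^C\delta$. Here $L_0$ and $L_1$ are differential operators on $\Gamma$ of order at most $0$ and $1$, independent of $j$ and $\delta$, whose coefficients are uniformly bounded in $C^1$.
\end{prop}

\begin{lemma}\label{step}
For $0\leq i<n$, $G_i$ forces $G_{i+1}$.
\end{lemma}
\begin{proof}
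Write $c_j=k_j\lb_j^{i-1/2}$, $G=G_i$, $G^+=G_{i+1}$, $R=R_i$, and let $S:=\sum c_j\nabla b_j\otimes\nabla b_j$. Then
\begin{equation}\label{ids}
\sum c_jb_j\nabla b_j=\tfrac12\nabla G,\qquad\sum c_jb_j\nabla^2b_j=\tfrac12\nabla^2G-S,\qquad R=(d-2)\tr S-(d-1)G^+ .
\end{equation}
Since $\|G\|_{C^4}\leq M^C$, interpolation gives $\|G\|_{C^2}\leq M^C\|G\|^{1/2}$. For the variation \eqref{variation}, one has $\|h\|_{C^{s_0}}\leq C\delta^{-s_0}$, and two integrations by parts in \eqref{hadamard} give $\lb_j'=O(M^C\delta^2)$.

We first differentiate $G$. By \eqref{material}, \eqref{ids} and Proposition \ref{expansion}, at the point $x_0$,
$$
\mathrm dG[h]=\delta ae^{\ii\varphi/\delta}\big[G^+-\tr S+S(\theta_0,\theta_0)\big]+O\big(\delta^{-1}\|G\|_{C^2}+M^C\delta^2\big).
$$
When $\theta_0$ runs over an orthonormal basis of $T_{x_0}\Gamma$, the brackets add up to $-R(x_0)$. Since $x_0$ is arbitrary, we obtain, for all $\delta\in(0,1)$,
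\begin{equation}\label{ineq1}
\|R\|\leq M^C\big(\delta+\delta^{-C}(\|G\|^{1/2}+\|\mathrm dG\|)\big).
\end{equation}

We next differentiate $R$. At $x_0$, Proposition \ref{expansion} gives
$$
\nabla\beta_j=-\delta^{-1}e^{\ii\varphi/\delta}\Big[\big(\ii\delta^{-1}ab_j+a\,\partial_\theta b_j+\ii L_0b_j\big)\theta_0+a\nabla b_j+b_j\nabla(a\mu)\Big]+O(M^C).
$$
In $\sum c_j\nabla b_j\cdot\nabla\beta_j$, the terms containing an undifferentiated $b_j$ are multiples of $\nabla G$. The terms of \eqref{material} containing $V_T$ or $\mathrm{II}$ are $O(M^C)$. Therefore, at $x_0$,
$$
\mathrm dR[h]=-2\delta^{-1}ae^{\ii\varphi/\delta}\big[R+(d-2)S(\theta_0,\theta_0)\big]+O\big(\delta^{-2}\|G\|_{C^1}+M^C\big).
$$
This time the brackets add up to $(d-1)R+(d-2)\tr S=d\cdot R+(d-1)G^+$. Hence, for all $\delta\in(0,1)$,
\begin{equation}\label{ineq2}
\|G^+\|\leq M^C\big(\delta+\|R\|+\delta^{-C}(\|G\|^{1/2}+\|\mathrm dR\|)\big).
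\end{equation}

Given $p$, we use these inequalities with $\delta=e^{-\Lambda^{p+1}}$. By Lemma \ref{diff} and \eqref{ineq1}, $G$ forces $R$. By Lemma \ref{diff} and transitivity, $G$ also forces $\mathrm dR$. By \eqref{ineq2}, it forces $G^+$.
\end{proof}

\subsection{End of the proof of Theorem \ref{dioph}}
By \eqref{hadamard}, $\mathrm d(k\cdot\omega)[h]=-\frac12\int_\Gamma h\,(\nu_0\cdot\nu)\,G_0$. The choice $h=G_0$ yields
$$\|G_0\|^{d+1}\leq C\|G_0\|_{L^2}^2\|G_0\|_{C^1}^{d-1}\leq M^C\|\mathrm d(k\cdot\omega)\|.$$
By Lemmas \ref{diff} and \ref{step}, $k\cdot\omega$ thus forces each of $G_0,\dots,G_{n-1}$.

On the other hand, choose $j$ with $k_j\neq0$, and let $\mathsf p(\lb)$ be the product of the factors $\lb-\lb_{j'}$ over the other indices $j'$ with $k_{j'}\neq0$. This polynomial has degree less than $n$. Hence $k_j\lb_j^{-1/2}\mathsf p(\lb_j)b_j^2$ is a linear combination of $G_0,\dots,G_{n-1}$ with coefficients $O(M^C)$. On $\cO_J$, its norm is at least $M^{-C}$, by Lemma \ref{basic}(i). It follows that $\max_{i<n}\|G_i\|>e^{-\Lambda^4}$ everywhere on $\cO_J$, for $J$ large.

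Consequently, there exists $p$ such that, for all large $J$ and all $k$,
$$\PP\big(\cO_J\cap\{|k\cdot\omega|\leq e^{-\Lambda^p}\}\big)\leq ne^{-\Lambda^4}.$$
There are at most $(2J+1)^n$ vectors $k$. By Lemma \ref{gap}, the inequality of Definition \ref{def:dioph} fails at rank $J$ with probability at most $e^{-\Lambda^3/2}+n(2J+1)^ne^{-\Lambda^4}$. This is summable in $J$. The Borel--Cantelli lemma, applied for each $n$, completes the proof.\qed

\section{Proof of Proposition \ref{expansion}}\label{sec:exp}

The statement amounts to computing three terms of the symbol of a Dirichlet-to-Neumann operator, as in \cite{LU}. We give a direct construction in order to control the remainder. Let $y$ be the distance to $\Gamma$, let $Y:=y/\delta$, and set $B:=ab_j$. Expanding the coefficients of $\Delta$ in the normal coordinates $(x,y)$, we get
$$
\delta^2e^{-\ii\varphi/\delta}(\Delta+\lb_j)e^{\ii\varphi/\delta}\sim\partial_Y^2-\mu^2+\delta\mathcal T_1+\delta^2\mathcal T_2+\cdots,
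$$
where the $\mathcal T_i$ are differential operators whose coefficients are polynomials in $Y$. The operator $\mathcal T_1-2\ii\mu\partial_\theta$ contains no tangential derivative, and $\mathcal T_2-\Delta_\Gamma-\lb_j$ contains at most one. Neither of them depends on $j$.

Put $w_0:=Be^{-\mu Y}$. For $1\leq i\leq5$, let $w_i$ be the unique solution of
$$
(\partial_Y^2-\mu^2)w_i=-\sum_{i'=1}^i\mathcal T_{i'}w_{i-i'},\qquad w_i|_{Y=0}=0,
$$
which is a polynomial in $Y$ times $e^{-\mu Y}$. The operator $\partial_Y^2-\mu^2$ maps $Ye^{-\mu Y}$ to $-2\mu e^{-\mu Y}$, and $Y^2e^{-\mu Y}$ to $(2-4\mu Y)e^{-\mu Y}$. Thus
\begin{align*}
w_1&=\ii(\partial_\theta B)\,Ye^{-\mu Y}+\cdots,\\
w_2&=\Big(-\frac{Y^2}2\,\partial_\theta^2B+\frac Y{2\mu}\,(\Delta_\Gamma-\partial_\theta^2+\lb_j)B\Big)e^{-\mu Y}+\cdots .
\end{align*}
The dots stand for operators independent of $j$, of order $0$ and at most $1$ respectively, applied to $B$.

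Let $w$ be the product of $e^{\ii\varphi/\delta}\sum_{i\leq5}\delta^iw_i(x,y/\delta)$ by a fixed cut-off in $y$, equal to $1$ near $y=0$. Then $w=vb_j$ on $\Gamma$, and $(\Delta+\lb_j)w=O(M^C\delta^3)$ in $C^1(\overline\Omega)$. Since $|\psi_j|\leq M^Cy$, we also have $\langle w,\psi_j\rangle=O(M^C\delta^2)$. By \eqref{hadamard}, the function $z:=\psi_j'+w$ vanishes on $\Gamma$ and satisfies
$$(\Delta+\lb_j)z+\lb_j'\psi_j=(\Delta+\lb_j)w.$$
Estimate \eqref{inverse} gives $\|z\|_{C^2}\leq M^C\delta^2$.

Finally, $\beta_j=-\partial_\nu w-vHb_j+\partial_\nu z$, with $\partial_\nu=-\delta^{-1}\partial_Y$. The terms $w_0,w_1,w_2$ and $vHb_j$ produce the bracket in the statement. The terms $w_3,w_4,w_5$ and $z$ are $O(M^C\delta^2)$ in $C^0(\Gamma)$ and $O(M^C\delta)$ in $C^1(\Gamma)$, and they form $r_j$.\qed

\section{Proof of Theorem \ref{main}}\label{sec:main}

By Theorem \ref{dioph}, we may assume that $\Omega$ is log-Diophantine. By reversibility, it suffices to consider $t\geq0$. From now on, $\|\cdot\|$ is the norm of $L^2(\Omega)$ and $\eps$ is small. We write $x\lessapprox x'$, or $x=\tO(x')$, if $|x|\leq C_c\,\eps^{-c}x'$ for every $c>0$. All estimates are uniform with respect to the data, to the mode under consideration and to the time $\sigma$ introduced below.

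\subsection{Choice of the parameters}
Set $\ell:=\log(1/\eps)$ and
$$
T:=\eps^{-r},\qquad L:=\eps^{-1/2},\qquad N:=e^{(\log\ell)^2},\qquad\eta:=e^{-\sqrt\ell},\qquad s:=\big\lceil\ell\,(\log\ell)^{-3/2}\big\rceil .
$$
These choices ensure that
\begin{equation}\label{param}
N+\eta^{-1}+K_s\lessapprox1,\qquad(N/2)^{-s}=O(\eps^\infty),\qquad e^{-(\log N)^p}\geq\sqrt\eta\quad\textrm{for each fixed }p .
\end{equation}

Let $\chi^0$ be a Gevrey function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0\leq\sigma\leq T$, let $u^\sigma$ be the solution of \eqref{switched} with
$$\chi(t)=\chi^0(-t/L)\,\chi^0((t-\sigma)/L).$$
It coincides with the solution of $(W_\Omega)$ on $[0,\sigma]$, and it solves the free equation outside $[-L,\sigma+L]$. Our first bootstrap assumption is that the solution of $(W_\Omega)$ exists on $[0,\sigma]$ and satisfies
\begin{equation}\label{H1}
\cN_q\leq\ell\eps\qquad\textrm{on }[0,\sigma].
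\end{equation}
Then $u^\sigma$ is global, and
\begin{equation}\label{apriori}
\sup_\R\cN_q(u^\sigma)\lessapprox\eps,\qquad
\sup_{t\leq0}\cN_s(u^\sigma)+\sup_\R\cN_s(u^0)\lessapprox\eps,\qquad
\sup_\R\cN_{2q+2}(u^\sigma)\leq\eps^{-C_0},
\end{equation}
where $C_0$ depends only on $r$ and $q$. Indeed, the first two bounds follow from Lemma \ref{energy} by a continuity argument on the transition intervals, because $K_sL\,\tO(\eps)\to0$, and from \eqref{en3} with $F=0$ beyond them. The third one is obtained by applying \eqref{en1} and \eqref{en3} successively at the orders $q+1,\dots,2q+2$.

Put $\vartheta:=4/(d+4)$. We fix integers
$$B\geq\max\{C_0+4,\ (r+3)/\vartheta\},\qquad m:=B+r+2 .$$
Until the last paragraph of the section, we write $u$ for $u^\sigma$.

\subsection{Decomposition in time frequency}
Let $\cL:=\{j:\omega_j\leq N\}$, so that $\#\cL\lessapprox1$. Let $P$ be the orthogonal projection onto the modes $j\notin\cL$. Define
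$$
\cH:=\{\omega_j:j\notin\cL\}\cup[N^2,\infty),\qquad
\Sigma_n:=\{k\cdot\omega:\ k\in\Z^{\cL},\ |k|_1\leq n\}.
$$

\begin{lemma}\label{sep}
For fixed $n$ and small $\eps$, the three sets $\Sigma_n$, $\cH+\Sigma_n$ and $-\cH+\Sigma_n$ are at mutual distance at least $\sqrt\eta$. So are the points of $\Sigma_n$ which correspond to distinct vectors $k$.
\end{lemma}
\begin{proof}
Since $\Sigma_n\subset[-nN,nN]$, the claim is clear whenever an element of $[N^2,\infty)$ is involved. In the other cases, the difference to be estimated is a combination $k\cdot\omega$ of frequencies below $N^2$, with $0<|k|_1\leq2n+2$. There are at most $CN^{2d}$ such frequencies. We conclude by Definition \ref{def:dioph} and \eqref{param}.
\end{proof}

Let $\phi$ be an even cut-off, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $j\in\cL$, set $\pi_j^\pm(\tau):=\phi((\tau\mp\omega_j)/\eta)$. Let $\pi^+$ be equal to $1$ within distance $\eta$ of $\cH$ and supported within distance $2\eta$ of $\cH$, with derivatives of order $i$ bounded by $C_i\eta^{-i}$. Set $\pi^-(\tau):=\pi^+(-\tau)$. All these symbols have disjoint supports. We denote their sum by $\pi$, and we put
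$$\sG(\tau):=(1-\pi(\tau))(A-\tau^2)^{-1}.$$
On the support of $\sG$, one has $|\tau|\leq N^2$, and the resolvent is bounded on $L^2$ by $(\eta\omega_1)^{-1}$. It is also $\tO(1)$ on $L^\infty$, because
$$(A-\tau^2)^{-1}=\sum_{i<d}\tau^{2i}A^{-i-1}+\tau^{2d}A^{-d}(A-\tau^2)^{-1},$$
where $A^{-1}$ is bounded on $L^\infty$ and $A^{-d}$ maps $L^2$ to $L^\infty$. By \eqref{mikhlin}, the multipliers $\pi_j^\pm$, $\pi^\pm$, $\sG$, $D\sG$ and $A\sG$ have norm $\tO(1)$ on $X_2$ and on $X_\infty$.

The equation $\Box u=F$ gives
\begin{equation}\label{LS}
u=z+\sG F,\qquad z:=\pi u=z_0+z_++z_- ,
\end{equation}
where
$$z_\pm:=\pi^\pm u,\qquad z_0:=\sum_{j\in\cL}(Z_j+\overline{Z_j}),\qquad Z_j:=\pi_j^+u .$$
These functions are $\tO(\eps)$ in $X_\infty$, and $z_-=\overline{z_+}$.

We now solve \eqref{LS} approximately in terms of $z$. Set $\tilde\chi:=\phi(D/\eta)\chi$. Since $\chi^{(i)}=O(L^{-i})$, we have $\chi-\tilde\chi=O(\eps^\infty)$ in $C^{1/2}(\R)$. Define the polynomial maps
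$$
\mathfrak f(v):=\tilde\chi\sum_{i=2}^m\frac{\partial_u^if(x,0)}{i!}\,v^i,\qquad\cP_0(z):=0,\qquad\cP_{i+1}(z):=z+\sG\,\mathfrak f(\cP_i(z)),
$$
and put $\cP:=\cP_m$, $\cQ:=\mathfrak f\circ\cP_{m-1}$. Thus $\cP(z)=z+\sG\cQ(z)$, and all the terms of $\cQ$ have degree at least $2$. By induction, the terms of $\cP_{i+1}-\cP_i$ have degree at least $i+1$. Hence
\begin{equation}\label{rest}
\textrm{all the terms of }\ \mathfrak f\circ\cP-\cQ\ \textrm{ have degree at least }m+1 .
\end{equation}
Each term of these maps is multilinear, with norm $\tO(1)$ on $X_\infty$. The same bound holds with values in $X_2$ when one of the arguments is measured in $X_2$. Since $F-\mathfrak f(u)=\tO(\eps^{m+1})$ in $X_\infty$, induction in \eqref{LS} gives $u-\cP_i(z)=\tO(\eps^{i+1})$ for $i\leq m$. In particular,
\begin{equation}\label{approx}
u=\cP(z)+\tO(\eps^{m+1}),\qquad F=\cQ(z)+\tO(\eps^{m+1})\qquad\textrm{in }X_\infty .
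\end{equation}
Finally, let $n=n(m)$ bound the total number of factors $z$ and $\tilde\chi$ in a term of $\cQ$. We use Lemma \ref{sep} with this $n$.

\subsection{The high modes}
Our second bootstrap assumption is
\begin{equation}\label{H2}
y(\sigma):=\|\pi^+u^\sigma\|_{X_2}\leq\eps^B .
\end{equation}

\begin{prop}\label{high}
Under \eqref{H1} and \eqref{H2}, one has $y(\sigma)\leq\eps^{B+1}$.
\end{prop}
\begin{proof}
Write $y=y(\sigma)$ and $\mathfrak e:=\eps^m+y^{1+\vartheta}$. Error terms are measured in $X_2$.

\smallskip\noindent\emph{Step 1: a linear equation.} The heat semigroup gives $\|v\|_{L^\infty}\leq Ct^{-d/4}\|v\|+t\|Av\|_{L^\infty}$ for all $t>0$, and hence $\|v\|_{L^\infty}\leq C\|v\|^\vartheta\|Av\|_{L^\infty}^{1-\vartheta}$. As $q\geq d+4$, we have $\|Az_+\|_{X_\infty}\lessapprox\eps$. It follows that $\|z_+\|_{X_\infty}\lessapprox y^\vartheta$. Taylor's formula in \eqref{approx} then yields
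$$
F=\cQ(z_0)+F_++\overline{F_+}+\tO(\mathfrak e),\qquad F_+:=\cQ'(z_0)z_+=\tO(\eps y).
$$
The spectra of $\cQ(z_0)$, $F_+$ and $\overline{F_+}$ lie within distance $2n\eta$ of $\Sigma_n$, $\cH+\Sigma_n$ and $-\cH+\Sigma_n$ respectively. By Lemma \ref{sep},
\begin{equation}\label{zplus}
\Box z_+=\pi^+F=\pi^+F_++\tO(\mathfrak e),\qquad\pi F_+=\pi^+F_+ .
\end{equation}
Set $w:=\cP'(z_0)z_+=z_++\sG F_+$. Since $\Box\sG=1-\pi$, we obtain $\Box w=F_++\tO(\mathfrak e)$. The function $V:=\mathfrak f'(\cP(z_0))$ is real, and differentiation of \eqref{rest} gives $Vw=F_++\tO(\eps^m)$. Therefore
$$\Box w=Vw+\tO(\mathfrak e).$$
It follows that the charge $Q(t):=\mathrm{Im}\,\langle\partial_tw,w\rangle$ satisfies
\begin{equation}\label{charge}
|Q'(t)|\lessapprox\mathfrak e\,y .
\end{equation}

\noindent\emph{Step 2: the charge controls $y$.} For a function $v$, put $a_\pm[v]:=A^{-1/4}(\partial_t\pm\ii\sqrt A)v$. Then
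$$4Q=\|a_+[w]\|^2-\|a_-[w]\|^2.$$
Let $Y:=\sup_t(\|a_+[z_+]\|+\|a_-[z_+]\|)$, which is finite. It bounds $\|A^{1/4}z_+\|$ and $\|A^{-1/4}\partial_tz_+\|$. Applying the inequality $\|v\|^2\leq\|A^{1/4}v\|\,\|A^{-1/4}v\|$ to $v=z_+(t)-z_+(t')$, we get $y\leq CY$.

The spectrum of $z_+$ lies in $[1,\infty)$, where $\tau+\sqrt A$ is invertible, and $(\partial_t+\ii\sqrt A)a_-[z_+]=A^{-1/4}\Box z_+$. By \eqref{mikhlin}, \eqref{zplus} and the identity $w-z_+=\sG F_+$,
\begin{equation}\label{aminus}
a_-[z_+]=\tO(\eps y+\mathfrak e),\qquad a_\pm[w]=a_\pm[z_+]+\tO(\eps y).
\end{equation}

\noindent\emph{Step 3: the free regions.} There are vectors $\alpha_{\rm in},\alpha_{\rm out}$ such that $a_+[u](t)$ equals $e^{\ii t\sqrt A}\alpha_{\rm in}$ for $t\leq-L$ and $e^{\ii t\sqrt A}\alpha_{\rm out}$ for $t\geq\sigma+L$. The derivatives of the symbol $\pi^+$ are $\tO(1)$ in $L^1(\R)$, so its kernel is $\tO(|t|^{-i})$ for each fixed $i\geq1$. Since $\pi^+(\sqrt A)=P$, we deduce that
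\begin{equation}\label{free}
a_+[z_+](t)=\begin{cases}e^{\ii t\sqrt A}P\alpha_{\rm in}+O(\eps^\infty)&\textrm{for }t\leq-2L,\\ e^{\ii t\sqrt A}P\alpha_{\rm out}+O(\eps^\infty)&\textrm{for }t\geq\sigma+2L,\end{cases}
\end{equation}
uniformly in $L^2(\Omega)$. Thus $\|a_+[z_+]\|$ is constant, up to $O(\eps^\infty)$, on each of these half-lines. Moreover, \eqref{param} and \eqref{apriori} give
$$\|P\alpha_{\rm in}\|\leq CN^{1-s}\cN_s(u)(-L)=O(\eps^\infty).$$

\noindent\emph{Step 4: conclusion.} For $-2L\leq t\leq\sigma+2L$, integration of \eqref{charge} gives
$$\|a_+[w](t)\|^2\leq\|a_-[w](t)\|^2+\|a_+[w](-2L)\|^2+\tO(T\mathfrak e\,y).$$
Together with \eqref{aminus} and \eqref{free}, this implies $Y\lessapprox\eps Y+\mathfrak e+(T\mathfrak eY)^{1/2}$. Hence
$$y\leq CY\lessapprox T\mathfrak e\leq\eps^{-r}\big(\eps^m+\eps^{B+B\vartheta}\big)\leq2\eps^{B+2}.\qedhere$$
\end{proof}

\subsection{The low modes}
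Under \eqref{H1} and \eqref{H2}, the expansions \eqref{approx} reduce to
\begin{equation}\label{approx0}
u=\cP(z_0)+\tO(\eps^B),\qquad F=\cQ(z_0)+\tO(\eps^B)\qquad\textrm{in }X_2 .
\end{equation}
Let $P_j$ be the orthogonal projection onto $\psi_j$, and set $\zeta:=\frac12(u-\ii A^{-1/2}\partial_tu)$. Then $u=\zeta+\overline\zeta$, $E_j=2\omega_j^2\|P_j\zeta\|^2$, and
\begin{equation}\label{zeta}
(D-\sqrt A)\zeta=-\tfrac12A^{-1/2}F,\qquad(D+\sqrt A)\overline\zeta=\tfrac12A^{-1/2}F .
\end{equation}
For $j\in\cL$, Lemma \ref{sep} shows that the symbols $(\pi_j^+(\tau)-P_j)(\tau-\sqrt A)^{-1}$ and $\pi_j^+(\tau)(\tau+\sqrt A)^{-1}$ are smooth, and that they define multipliers of norm $\tO(1)$ on $X_2$. We apply them to \eqref{zeta} and to its time derivative. Since $\cN_q(F)\lessapprox\eps^2$, we get
\begin{equation}\label{Zj}
Z_j=P_j\zeta+\tO(\eps^2),\qquad\partial_tZ_j=\ii\omega_jP_j\zeta+\tO(\eps^2)\qquad\textrm{in }X_2 .
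\end{equation}

\begin{prop}\label{low}
Under \eqref{H1} and \eqref{H2}, one has $|E_j(t)-E_j(0)|\lessapprox\eps^3$ for $j\in\cL$ and $0\leq t\leq\sigma$.
\end{prop}
\begin{proof}
For $\theta\in\R/2\pi\Z$, let $z^\theta$ be obtained from $z_0$ by replacing $Z_j+\overline{Z_j}$ with $e^{\ii\theta}Z_j+e^{-\ii\theta}\overline{Z_j}$. Expand $\cQ(z^\theta)$ in the variables $Z_i,\overline{Z_i}$. Each term has its spectrum within $2n\eta$ of a point $k\cdot\omega\in\Sigma_n$, and it depends on $\theta$ through the factor $e^{\ii k_j\theta}$. By Lemma \ref{sep}, the multiplier $\pi_i^\pm$ retains only the terms with $k=\pm\mathbf 1_i$, and $\pi^\pm$ retains none. By \eqref{approx0}, $\Box Z_i=\pi_i^+\cQ(z_0)+\tO(\eps^B)$. Consequently,
$$\Box z^\theta=\pi\cQ(z^\theta)+\tO(\eps^B).$$
In view of \eqref{rest}, the real functions $v^\theta:=\cP(z^\theta)$ then satisfy
$$\Box v^\theta=\mathfrak f(v^\theta)+\tO(\eps^B)\qquad\textrm{in }X_2,\textrm{ uniformly in }\theta.$$

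Let $I(t)$ be the mean value in $\theta$ of $\langle\partial_tv^\theta,\partial_\theta v^\theta\rangle$, and let $\mathfrak F$ be a primitive of $\mathfrak f$ with respect to $v$. Up to an error $\tO(\eps^B)$, the derivative $I'(t)$ is the mean value of
$$
\partial_\theta\Big(\tfrac12\|\partial_tv^\theta\|^2-\tfrac12\|\nabla v^\theta\|^2+\int_\Omega\mathfrak F(v^\theta)\Big),
$$
which is zero. Hence $|I(t)-I(0)|\lessapprox T\eps^B\leq\eps^3$ on $[0,\sigma]$.

On the other hand, $v^\theta-z^\theta=\sG\cQ(z^\theta)$ is $\tO(\eps^2)$, and so are its derivatives in $t$ and $\theta$. By \eqref{Zj},
$$I=2\,\mathrm{Im}\,\langle\partial_tZ_j,Z_j\rangle+\tO(\eps^3)=E_j/\omega_j+\tO(\eps^3).$$
Since $\omega_j\lessapprox1$, the proposition follows.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
We still assume \eqref{H1} and \eqref{H2}, and we improve \eqref{H1}.

We begin with $Pu$. By \eqref{Zj}, $P\cP(z_0)=\tO(\eps^2)$ in $X_2$. The spectrum of $\cP(z_0)$ lies in $[-N^2,N^2]$, so Bernstein's inequality gives the same bound for the time derivatives of any fixed order. The difference $u-\cP(z_0)$ is $\tO(\eps^B)$ by \eqref{approx0}, and its time derivative of order $2q+2$ is $\tO(\eps^{-C_0})$ by \eqref{apriori}. By the Landau--Kolmogorov inequality, its derivatives of order at most $q+1$ are $\tO(\eps^{(B-C_0)/2})$ in $L^\infty(\R;L^2)$. Hence $\|\partial_t^iPu\|\lessapprox\eps^2$ for $i\leq q+1$. The equation then gives $\|A\partial_t^iPu\|\lessapprox\eps^2$ for $i\leq q-1$, and therefore
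\begin{equation}\label{Pu}
\mathcal E_q(Pu)\lessapprox\eps^2 .
\end{equation}

Next, let $u_\cL:=(1-P)u$. Repeated use of \eqref{zeta} shows that, for $i\leq q-1$,
$$
\|\nabla\partial_t^iu_\cL\|^2+\|\partial_t^{i+1}u_\cL\|^2=4\|\sqrt A\,\partial_t^i(1-P)\zeta\|^2=2\sum_{j\in\cL}\omega_j^{2i}E_j+\tO(\eps^3).
$$
The left-hand side is at most $C\eps^2$ at $t=0$, by Lemma \ref{energy}. It varies by $\tO(\eps^3)$ on $[0,\sigma]$, by Proposition \ref{low}. Combining this with \eqref{Pu} and \eqref{en2}, and using Proposition \ref{low} once more, we obtain
\begin{equation}\label{final}
\cN_q(u)(t)\leq C\eps,\qquad\sum_{j\geq1}|E_j(t)-E_j(0)|\lessapprox\eps^3\qquad\textrm{for }0\leq t\leq\sigma .
\end{equation}

It remains to run the continuity argument. For $\sigma=0$, \eqref{H1} holds strictly, by Lemma \ref{energy}. So does \eqref{H2}: the function $\pi^+u^0$ is obtained by applying the symbol $\pi^+(\tau)\tau^{1-s}$ to $D^{s-1}u^0$, and it is $O(\eps^\infty)$ in $X_2$ by \eqref{mikhlin}, \eqref{param} and \eqref{apriori}.

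Since $f$ is Lipschitz in $u$ and the equation is free outside a bounded interval, the energy inequality shows that $\sigma\mapsto u^\sigma$ is continuous with values in $X_2$ as long as \eqref{H1} holds. Thus $y(\sigma)$ is continuous. Whenever \eqref{H1} and \eqref{H2} hold, Proposition \ref{high} and \eqref{final} improve both of them strictly, and the solution can be continued beyond $\sigma$. They consequently hold up to $\sigma=T$. Estimate \eqref{final} with $\sigma=\eps^{-r}$ is the conclusion of Theorem \ref{main}.\qed

\appendix
\section{Proof of Lemma \ref{energy}}\label{app}

For $j\leq s$, the function $\partial_t^jF$ is a sum of at most $K_s$ terms of the form
$$
\chi^{(j_0)}\,(\partial_u^if)(x,u)\,\partial_t^{j_1}u\cdots\partial_t^{j_i}u,\qquad j_0+\cdots+j_i=j,\quad j_1,\dots,j_i\geq1 .
$$
Write $\min(s-j,q)=q-a(j)$, where $a(j):=\max(j-s+q,0)$. For $s\geq q$, the function $a$ is nondecreasing and superadditive. Since $q>d/2$, multiplication maps $H^{q-a}\times H^{q-a'}$ to $H^{q-a-a'}$ whenever $a+a'\leq q$. Moreover,
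$$\|(\partial_u^if)(x,u)\|_{H^q}\leq K_s(1+\|u\|_{H^q})^q\qquad\textrm{for }i\leq s.$$
For $i=0$ and $i=1$, one factors $u^2$ out of $f$ and $u$ out of $\partial_uf$. This proves \eqref{en1}.

The terms $j=s$ and $j=s-1$ of $\cN_s(u)$ are bounded by $C\mathcal E_s(u)$. For $j\leq s-2$, apply elliptic regularity to
$$A\partial_t^ju=\partial_t^jF-\partial_t^{j+2}u.$$
Only estimates of order at most $q$ are used, so their constant does not depend on $s$. Downward induction on $j$ gives \eqref{en2}, with a constant $C^s$. Estimate \eqref{en3} follows from \eqref{en2} and from the energy inequality for $\partial_t^ju$, $j\leq s-1$.

For the last assertion, put $\mu:=\eps s^{\alpha s}$. We claim that $\|u_j\|_{C^{s-j}}\leq(2d)^j\mu$ for $j\leq s$. This holds for $j=0,1$. Assume it up to the rank $j+1$, and write
$$u_{j+2}=\Delta u_j+\partial_t^jF|_{t=0}.$$
If $(2d)^s\mu\leq1$, the formulas of Leibniz and Fa\`a di Bruno bound the last term in $C^{s-j-2}$ by $K_s\mu^2$. This is at most $\mu$ as soon as $\eps\leq1/K_s'$ for a suitable $K'_s$. The claim follows by induction, and it implies $\cN_s(u)(0)\leq K_s\eps$.\qed

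\end{document}
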